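\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{hyp}{Hypothesis}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcounter{rem}[section]
\renewcommand{\therem}{\thesection.\arabic{rem}}
\newcommand{\rem}{\par\medskip\noindent\refstepcounter{rem}\textsc{Remark \therem}\ }
\newcommand{\bPf}{\noindent\textsc{Proof}\ }
\newcommand{\ePf}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zn}{\Z/n\Z}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
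\newcommand{\ord}{\mathrm{ord}}
\newcommand{\inv}{\mathrm{inv}}

\begin{document}
\title{Capitulation of Ideal Classes in\\ Cyclotomic Extensions of Prime Conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gras has conjectured that the $p$-class group of a totally real number field $K$ capitulates in $K(\mu_\ell)$ for infinitely many prime numbers $\ell$. We prove this for every $K$, and for all $p$ at once, up to an exponent which depends only on the degree. If $d$ is the degree of the normal closure of $K$, then the $(2d)^{22}$-th power of every ideal of $K$ becomes principal in $K(\mu_\ell)$ for a set of primes $\ell$ of positive lower density. The conjecture itself follows when $p\nmid 2d$. The proof combines a reciprocity law for the norms of relations between ideal classes with an estimate for pencils of $p$-adic matrices.
\end{abstract}

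\section{Introduction}

In all that follows, $K$ is a totally real number field, $F$ is its normal closure over $\Q$, and $\Delta:=\Gal(F/\Q)$ has order $d$. An ideal class of $K$ \emph{capitulates} in an extension if its ideals become principal there. Given $n\geq 1$ and a prime number $\ell\equiv 1\pmod{2n}$, we write $M_{\ell,n}$ for the subfield of $\Q(\mu_\ell)$ of degree $n$. It is real and cyclic, and $\ell$ is totally ramified in it. Our subject is the extension map
\[
\Cl(K)\longrightarrow \Cl(KM_{\ell,n}).
\]
The class group of $K$ is known to capitulate in $K(\mu_f)$ for a suitable integer $f$. Gras conjectured that, for each primary component, $f$ can be taken to be a prime number. We shall show that $\ell$ can be chosen so that the image of the above map is killed by $(2d)^{22}$, however large the rank and exponent of $\Cl(K)$ may be. This gives the conjecture at the primes $p\nmid 2d$. Most of the work concerns the primes dividing $2d$. There we prove the conjecture only up to this bounded exponent, which we have not been able to remove.

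Let $\gamma$ generate the Galois group of $L:=FM_{\ell,n}$ over $F$, and put $T=\gamma-1$. The primes above $\ell$ give classes of $L$ which are killed by $T$, but they account for only one generator of the $\Z\Delta$-module $\Cl(F)$. To reach the others we lift a relation between ideal classes of $F$ to $L$, divide by $T$ and take the norm. The resulting map $\varphi$ obeys a reciprocity law, so it can be prescribed to a large extent by means of \v{C}ebotarev's theorem. A certain subgroup of capitulating classes is then almost stable under $\varphi$. We express this as a factorisation of a matrix pencil, and the $p$-adic maximum principle bounds the exponent of the quotient. The last step is what keeps the denominators of $\Z_p\Delta$ from accumulating as the number of generators grows.

Several of these ingredients have a history. The filtration of $\Cl(L)$ by the kernels of the powers of $T$, and its use to show that the algebraic norm vanishes, are due to Gras (see~\cite{GrasNorm}). The related link between capitulation and bounded class numbers in $\Z_p$-towers goes back to Greenberg~\cite{Greenberg}. Our reciprocity law is of the kind discovered by R\'edei~\cite{Redei}. Its proof by cochains is modelled on the construction of the Cassels--Tate pairing (see~\cite{MS}), and the relation between such triple products and the augmentation filtration is studied in~\cite{Sharifi,LLSWW}. The device of moving a pairing by varying a Frobenius element in a central extension appears, for instance, in Smith's work~\cite{Smith}.

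Section~\ref{sec:objects} introduces the lattices $P$ and $W$, a Galois group $\cG$ and the map $\varphi$. Section~\ref{sec:statements} states the conjecture, recalls earlier results and gives our main theorem, which Section~\ref{sec:changing} reduces to the case $K=F$. The reciprocity law is proved in Section~\ref{sec:rec} and the estimate for pencils in Section~\ref{sec:pencil}. They are combined in Section~\ref{sec:galois}.

We shall use the following notations and conventions. Number fields are subfields of $\bar\Q\subset\mathbb{C}$, and $G_k:=\Gal(\bar\Q/k)$. Class groups are taken in the wide sense. Groups of ideals and of ideal classes are written additively, and so is $\mu_n$ when it is the target of a cochain. We set
\[
A:=\Cl(F),\qquad h:=|A|,\qquad E:=\cO_F^\times,\qquad m:=2d,
\]
and write $I$ for the augmentation ideal of $\Z\Delta$. If $Y$ is a finitely generated abelian group then $Y_p:=Y\otimes\Z_p$. On any $\Delta$-module, $\Tr$ denotes the action of $\sum_{\sigma\in\Delta}\sigma$. The absolute value on $\bar\Q_p$ is written $|\cdot|$. Local invariants of classes in $H^2(\,\cdot\,,\mu_n)$ are viewed in $\Zn$. Their common sign is chosen so that, at a finite place $v$,
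\begin{equation}\label{eq:inv}
\inv_v(k_u\cup\chi)=\ord_v(u)\,\chi(\mathrm{Frob}_v)
\end{equation}
whenever $k_u$ is the Kummer class of $u$ and $\chi$ is an unramified character with values in $\Zn$.

\section{The Principal Objects}\label{sec:objects}

The constructions of this section, and those of Sections~\ref{sec:rec} and~\ref{sec:pencil}, are made under

\begin{hyp}\label{hyp}
$h>1$ and $n$ is a multiple of $h$.
\end{hyp}

\subsection{The Map $\lambda$ and the Lattices $P$ and $W$}

Let $p$ be a prime number and $\fM$ a maximal order of $\Q_p\Delta$ containing $\Z_p\Delta$. We need three standard facts (see~\cite[\S\S 17, 18, 41]{Reiner}).
\begin{itemize}
\item[(M1)] $d\,\fM\subset\Z_p\Delta$.
\item[(M2)] $\fM$ is a product of matrix rings $M_r(\cO)$, where $\cO$ is the valuation ring of a finite-dimensional division algebra over $\Q_p$. If $p\nmid d$, this algebra is an unramified field extension of $\Q_p$.
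\item[(M3)] Every $M_r(\cO)$-lattice is a direct sum of copies of the column module $\cO^r$, whose endomorphisms are the right multiplications by elements of $\cO$. Every matrix over $\cO$ can be diagonalised by invertible row and column operations.
\end{itemize}

\begin{lemma}\label{lem:lambda}
There is a homomorphism $\xi:F^\times\to\Z$, trivial on $\Q^\times$, for which the $\Delta$-homomorphism
\[
\lambda:F^\times\longrightarrow I,\qquad \lambda(x):=\sum_{\sigma\in\Delta}\xi(\sigma^{-1}x)\sigma
\]
satisfies $\lambda(E)_p\supset d^3I_p$ for every $p\mid h$.
\end{lemma}
\bPf Put $\bar E=E/\{\pm1\}$. Since $F$ is totally real, $\bar E\otimes\Q\cong I\otimes\Q$ as $\Q\Delta$-modules. So by (M3) there is an isomorphism $\fM\bar E_p\to\fM I_p$. By (M1), $d$ times this isomorphism maps $\bar E_p$ into $I_p$, with image containing $d^2I_p$. The condition on the image is open, by Nakayama's lemma, and $\Hom_\Delta(\bar E,I)$ is dense in $\prod_{p\mid h}\Hom_\Delta(\bar E_p,I_p)$. Hence some $\lambda_0\in\Hom_\Delta(E,I)$ satisfies $\lambda_0(E)_p\supset d^2I_p$ for all $p\mid h$.

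Let $\xi_0(x)$ be the coefficient of $1$ in $\lambda_0(x)$. As $F^\times/E$ is free, $\xi_0$ extends to $F^\times$, and we set $\xi(x):=\xi_0(x^d/N_{F/\Q}x)$. Then $\xi$ kills $\Q^\times$, so $\lambda$ takes values in $I$, and $\lambda=d\lambda_0$ on $E$.\ePf

Fix such a $\xi$, and a finite set $\Sigma$ of prime numbers whose prime divisors in $F$ generate $A$. Let $P$ be the group of ideals of $F$ supported above $\Sigma$, and $U$ the group of $\Sigma$-units of $F$. We define $\Z\Delta$-lattices
\[
W':=\{u^2\,:\,u\in U,\ \lambda(u)=0\},\qquad W:=W'\oplus\Z\Delta
\]
and a $\Delta$-homomorphism $D:W\to P$, which sends $u\in W'$ to the ideal $(u)$ and is zero on $\Z\Delta$. None of these objects depends on $n$. By Lemma~\ref{lem:lambda}, $\lambda$ induces an isomorphism $E\otimes\Q\to I\otimes\Q$. Hence $D$ induces an isomorphism $W'\otimes\Q\to P\otimes\Q$.

\rem\label{rem:extend} If $f\in\Hom(W',\Zn)$, then $2f$ extends to $F^\times$. Indeed, $U\cap\ker\lambda$ is a direct summand of $F^\times$, and $u\mapsto f(u^2)$ is a homomorphism on it which restricts to $2f$ on $W'$.

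\subsection{Kummer Characters and the Group $\cG$}

Put $\Gamma:=G_{F(\mu_n)}$ and $\zeta:=\exp(2\pi i/n)$. Let $a:G_F\to A$ be the surjection given by the Hilbert class field. For $g\in\Gamma$, define $\xi_g\in\Hom(F^\times,\Zn)$ by
\[
g(x^{1/n})/x^{1/n}=\zeta^{\xi_g(x)}.
\]

\begin{lemma}\label{lem:elements}
Let $f\in\Hom(F^\times,\Zn)$ and $c\in A$. Then $\Gamma$ contains
\begin{itemize}
\item[(i)] an element $y_0$ with $\xi_{y_0}=2f$,
\item[(ii)] an element $y$ with $\xi_y=4f$ and $a(y)=0$, and
\item[(iii)] an element $x$ with $\xi_x=0$ and $a(x)=2dc$.
\end{itemize}
\end{lemma}
\bPf Let $\iota\in G_F$ be complex conjugation. The kernel of the map
\[
F^\times/F^{\times n}\longrightarrow F(\mu_n)^\times/F(\mu_n)^{\times n}
\]
is $H^1(\Gal(F(\mu_n)/F),\mu_n)$. It is killed by $2$, since $\iota$ is central in this Galois group and acts by $-1$. So $2f$ factors through the image, and (i) follows from Kummer theory. For $g\in\Gamma$ we have $a(\iota g\iota)=a(g)$ and $\xi_{\iota g\iota}=-\xi_g$. Thus $y=y_0\iota y_0^{-1}\iota$ satisfies (ii).

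The group $\Gal(\Q(\mu_n)/\Q)$ is generated by its inertia subgroups, and the ramification indices of $F/\Q$ divide $d$. So the subgroup of $\Gal(F(\mu_n)/F)$ generated by inertia contains all $d$-th powers, and $d$ kills $A/a(\Gamma)$. Choose $x_0\in\Gamma$ with $a(x_0)=dc$. Then $x=x_0\iota x_0\iota$ satisfies (iii).\ePf

The remaining definitions depend on a class $c\in A$, to be chosen later. We put $\bar A:=A/\Z\Delta c$ and
\[
\cG:=\{g\in\Gamma\,:\,\xi_g(\Q^\times)=0,\ \xi_g(W')=0,\ a(g)\in\Z\Delta c\}.
\]
This is a normal subgroup of $G_\Q$ which contains the commutator subgroup $[\Gamma,\Gamma]$. We also define a finite $\Delta$-module
\[
\cE:=\Hom(W',\bar A)\big/\{f\circ D|_{W'}\,:\,f\in\Hom(P,\bar A)\}.
\]

\subsection{Admissible Primes and the Map $\varphi$}\label{sec:phi}

\begin{defn}
A prime $\fL$ of $\bar\Q$ above $\ell\notin\Sigma$ is \emph{admissible} if $\ell$ splits completely in $F(\mu_{2n})$, all elements of $\Sigma$ and of $W'$ are $n$-th powers modulo $\fL\cap F$, and the class of $\fL\cap F$ lies in $\Z\Delta c$.
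\end{defn}

Let $\fL$ be admissible, and put $M=M_{\ell,n}$ and $L=FM$. Then $L/F$ is cyclic of degree $n$. It is totally ramified above $\ell$, unramified elsewhere, and split at the infinite places and above $\Sigma$. We write $N$ for the norm from $L$ to $F$.

Identify the decomposition group of $\fL$ with $G_{\Q_\ell}$, and let $\upsilon:G_{\Q_\ell}\to\mu_n$ be the unramified homomorphism sending Frobenius to $\zeta$. It is the Kummer class of a generator of $\Z_\ell^\times/\Z_\ell^{\times n}$. By local class field theory there is therefore a unique surjection $\psi:G_\Q\to\Zn$ which cuts out $M$ and satisfies
\begin{equation}\label{eq:psi}
\inv_\ell(\psi\cup\upsilon)=1.
\end{equation}
Let $\gamma$ be the generator of $\Gal(L/F)$ with $\psi(\gamma)=1$, and put $T:=\gamma-1$.

By choosing one prime of $L$ above each prime in $P$, we obtain a homomorphism $s$ from $P$ to the ideals of $L$ with $N\circ s=\mathrm{id}$. Every $u\in W'$ is a local norm everywhere, so Hasse's norm theorem and Hilbert's Theorem~90 for ideals give $\beta\in L^\times$ and an ideal $\fB$ with
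\begin{equation}\label{eq:beta}
u=N\beta,\qquad s(Du)-(\beta)=T\fB.
\end{equation}

\begin{defn}
$\varphi(u)$ is the class of $N\fB$ in $\bar A$, and $[\varphi_\fL]$ is the class of $\varphi$ in $\cE$.
\end{defn}

The ideal $\fB$ is determined by $u$ and $s$ up to principal ideals, ideals extended from $F$ and primes above $\ell$. The norms of all of these are trivial in $\bar A$, so $\varphi$ is a well-defined homomorphism. Any other choice of $s$ has the form $s+Ts'$, and changes $\varphi$ by a map factoring through $D$. So $[\varphi_\fL]$ is independent of $s$. Since $\Delta=\Gal(L/M)$ commutes with $\gamma$ and permutes the choices of $s$, it follows that
\begin{equation}\label{eq:invariant}
[\varphi_\fL]\in\cE^\Delta.
\end{equation}

For $\alpha\in F^\times$ prime to $\ell$, define $\xi_\fL(\alpha)\in\Zn$ and $\lambda_\fL(\alpha)\in(\Zn)\Delta$ by
\[
\alpha^{(\ell-1)/n}\equiv\zeta^{\xi_\fL(\alpha)}\pmod{\fL},\qquad
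\lambda_\fL(\alpha):=\sum_{\sigma\in\Delta}\xi_\fL(\sigma^{-1}\alpha)\sigma.
\]
We shall use the following form of genus theory.

\begin{lemma}\label{lem:genus}
The kernel of $N:\Cl(L)/T\Cl(L)\to A$ is isomorphic to a subquotient of $(I/nI)/\lambda_\fL(E)$.
\end{lemma}
\bPf Represent a class of trivial norm by an ideal $\fX$ prime to $\ell$, and write $N\fX=(\alpha)$. Up to sign, $N_{F/\Q}\alpha$ is the norm of an ideal of $M$, so it is an $n$-th power modulo $\ell$. Thus $\lambda_\fL(\alpha)\in I/nI$. Norms of elements of $L$ prime to $\ell$ are killed by $\lambda_\fL$, so $\fX\mapsto\lambda_\fL(\alpha)$ defines a homomorphism from $\ker(N:\Cl(L)\to A)$ to $(I/nI)/\lambda_\fL(E)$.

Suppose that the class of $\fX$ lies in its kernel. After multiplying $\alpha$ by a unit we have $\lambda_\fL(\alpha)=0$. Then $\alpha$ is a local norm everywhere, so $\alpha=N\beta$ for some $\beta$. The ideal $\fX-(\beta)$ has trivial norm, so the class of $\fX$ lies in $T\Cl(L)$.\ePf

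\section{Statements of the Conjecture and the Results}\label{sec:statements}

\subsection{The Conjecture and Earlier Work}

Gras's conjecture (see~\cite{GrasCH,GrasNorm}) may be stated as follows.

\medskip
\noindent\textbf{Conjecture} $C(K,p)$\ \ \emph{Let $p^e$ be the exponent of $\Cl(K)_p$. There are infinitely many prime numbers $\ell\equiv1\pmod{2p^e}$ such that $\Cl(K)_p$ capitulates in $K(\mu_\ell)$.}
\medskip

If composite conductors are allowed, the corresponding statement is a theorem of Gras~\cite{Gras97}. It was proved in another way by Kurihara~\cite{Kurihara} and extended to other base fields by Bosca~\cite{Bosca}. In~\cite{GrasNorm}, Gras gives sufficient conditions for capitulation in terms of the structure of the class group of $KM_{\ell,p^N}$. He supports the conjecture there by computations for real quadratic and cyclic cubic fields, and predicts that the primes $\ell$ in question have non-zero density. The case in which $p$ divides the degree is of particular interest in~\cite{GrasCH}, where capitulation is related to the main conjecture for real abelian fields.

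\subsection{The Main Theorem}

\begin{thm}\label{thm:main}
Let $K$ be a totally real number field whose normal closure has degree $d$. There is a positive integer $n_0$ with the following property. For every positive multiple $n$ of $n_0$, the prime numbers $\ell\equiv1\pmod{2n}$ for which
\[
(2d)^{22}\,\Cl(K)\quad\mbox{capitulates in}\quad KM_{\ell,n}
\]
form a set of positive lower density.
\end{thm}

Since $KM_{\ell,n}\subset K(\mu_\ell)$ and $d$ divides $[K:\Q]!$, we deduce

\begin{cor}
For infinitely many prime numbers $\ell$, the image of $\Cl(K)$ in $\Cl(K(\mu_\ell))$ is killed by $(2\cdot[K:\Q]!)^{22}$. Conjecture $C(K,p)$ holds whenever $p\nmid 2d$.\ePf
\end{cor}

\rem The theorem has content at the primes dividing $2d$, because the exponent of $\Cl(K)_p$ is not bounded in terms of $d$. For example, there are real quadratic fields with an ideal class of any given order~\cite{Yamamoto}.

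\section{Changing $K$}\label{sec:changing}

In Section~\ref{sec:galois} we shall prove

\begin{thm}\label{thm:galois}
There is a positive integer $n_0$ such that, for every positive multiple $n$ of $n_0$, the group $m^{21}A$ capitulates in $FM_{\ell,n}$ for a set of primes $\ell\equiv1\pmod{2n}$ of positive lower density.
\end{thm}

\noindent\textsc{Proof of Theorem~\ref{thm:main}}\ Let $\ell$ be as in Theorem~\ref{thm:galois} and put $M=M_{\ell,n}$. If $\mathfrak a$ is an ideal of $K$, then $m^{21}\mathfrak a$ becomes principal in $FM$. Taking the norm, we find that $[FM:KM]\,m^{21}\mathfrak a$ becomes principal in $KM$. The degree $[FM:KM]$ divides $d$, and hence $m$.\ePf

\section{The Reciprocity Law for $\varphi$}\label{sec:rec}

\begin{thm}\label{thm:rec}
Fix $n$ and $c$. There exist a finite Galois extension $\Omega/\Q$, a finite set $S$ of prime numbers outside which $\Omega$ is unramified, and a homomorphism $\Phi:\cG\to\cE^\Delta$ with the following properties.
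\begin{itemize}
\item[(i)] Let $g\in\cG$, and let $\fL$ be a prime above $\ell\notin S$ whose Frobenius agrees with $g$ on $\Omega$. Then $\fL$ is admissible, the class of $\fL\cap F$ is $a(g)$, we have $\xi_\fL=\xi_g$ on $U$, and
\[
[\varphi_\fL]=\Phi(g).
\]
\item[(ii)] If $x,y\in\Gamma$ and $\xi_x=0$, then $\Phi(xyx^{-1}y^{-1})$ is the image under $\Tr$ of the class of the map $u\mapsto\xi_y(u)a(x)$.
\end{itemize}
\end{thm}
\bPf Put $\bar A^\vee=\Hom(\bar A,\Zn)$, and view its elements as unramified characters of $G_F$. Fix a basis $(u_i)$ of $W'$ and an $n$-th root of each $u_i$, and let $k_i:G_F\to\mu_n$ be the corresponding Kummer cocycle. The dual of $\cE$ is the finite group
\[
\Theta:=\ker(1\otimes D:\bar A^\vee\otimes W'\to\bar A^\vee\otimes P).
\]
Here $\theta=\sum_i\chi_i\otimes u_i$ is paired with $f\in\Hom(W',\bar A)$ by $\langle\theta,f\rangle=\sum_i\chi_i(f(u_i))$, and the condition $\theta\in\Theta$ says that
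\begin{equation}\label{eq:theta}
\sum_i\ord_v(u_i)\chi_i=0\qquad\mbox{for every finite place $v$ of $F$.}
\end{equation}
The $\chi_i$ are trivial at the real places. So by~(\ref{eq:inv}) and~(\ref{eq:theta}), the class of $\sum_ik_i\cup\chi_i$ in $H^2(F,\mu_n)\subset\mathrm{Br}(F)$ is locally trivial, and hence trivial. For each $\theta\in\Theta$ we choose a continuous cochain $e_\theta:G_F\to\mu_n$ with coboundary $\partial e_\theta=\sum_ik_i\cup\chi_i$. Explicitly,
\begin{equation}\label{eq:cochain}
e_\theta(\tau\tau')=e_\theta(\tau)+\tau e_\theta(\tau')-\sum_i\chi_i(\tau')k_i(\tau).
\end{equation}
Choose a lift $\tilde\sigma\in G_\Q$ of each $\sigma\in\Delta$, let $\log_\zeta:\mu_n\to\Zn$ be the isomorphism sending $\zeta$ to $1$, and define
\[
\Phi_\theta(g):=\sum_{\sigma\in\Delta}\log_\zeta\left(\tilde\sigma^{-1}e_\theta(\tilde\sigma g\tilde\sigma^{-1})\right)\qquad\mbox{for $g\in\cG$.}
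\]
The $\chi_i$ vanish on $\cG$, so $\Phi_\theta$ is a homomorphism by~(\ref{eq:cochain}).

Let $\Omega_0/\Q$ be a finite Galois extension which contains $F(\mu_n,U^{1/n})$ and the Hilbert class field of $F$, and is such that every $e_\theta$ factors through $\Gal(\Omega_0/F)$. Let $S$ consist of $\Sigma$, the primes dividing $2n$ and those ramified in $\Omega_0$. We obtain $\Omega$ from $\Omega_0$ by adjoining the $n$-th roots of $-1$ and of the elements of $S$.

Now let $g$ and $\fL$ be as in (i). The first three assertions of (i) follow from the definitions of $\cG$ and $\Omega$. Moreover each prime in $S$ is an $n$-th power modulo $\ell$, so the places of $F$ above $S$ split completely in $L$. We claim that
\begin{equation}\label{eq:claim}
\langle\theta,\varphi\rangle=\Phi_\theta(g)\qquad\mbox{for all $\theta\in\Theta$.}
\end{equation}

Choose $\beta_i$ and $\fB_i$ satisfying~(\ref{eq:beta}) for $u_i$. We may move $\fB_i$ within its ideal class, so we may take it to be a prime which is completely split over $F$. Then $\beta_i$ is a unit at every finite place that is not completely split over $F$. For $j\in\Zn$ choose an $n$-th root $\beta_{i,j}$ of $\gamma^j\beta_i$, in such a way that $\prod_j\beta_{i,j}$ is the chosen root of $u_i$. For $\tau\in G_F$ put
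\[
K_{i,j}(\tau):=\tau(\beta_{i,j-\psi(\tau)})/\beta_{i,j}\in\mu_n,\qquad b_i(\tau):=\sum_{j\in\Zn}jK_{i,j}(\tau).
\]
Then $\sum_jK_{i,j}=k_i$ and $K_{i,j}(\tau\tau')=K_{i,j}(\tau)+\tau K_{i,j-\psi(\tau)}(\tau')$. It follows that
\[
b_i(\tau\tau')=b_i(\tau)+\tau b_i(\tau')+\psi(\tau)\,\tau k_i(\tau'),
\]
that is, $\partial b_i=-\psi\cup k_i$. Therefore
\[
z:=\sum_ib_i\cup\chi_i-\psi\cup e_\theta
\]
is a $2$-cocycle with values in $\mu_n$. We calculate its invariant at each place $v$ of $F$.

(a) If $v$ is infinite, then $\psi$ and the $\chi_i$ vanish locally, so $\inv_vz=0$.

(b) Suppose that $v$ is finite, prime to $\ell$ and not completely split in $L$. Then $v$ does not lie above $S$, and the $\beta_i$ are units above $v$. So $z$ is locally inflated from the unramified quotient $\hat\Z$ of the decomposition group, and $\inv_vz=0$.

(c) Suppose that $v$ is finite and completely split in $L$, and fix a place $w$ of $\bar\Q$ above it. On the decomposition group of $w$ we have $\psi=0$, and $b_i$ is a Kummer cocycle of $\prod_{j=0}^{n-1}(\gamma^j\beta_i)^j$. By~(\ref{eq:inv}),
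\[
\inv_vz=\sum_i\chi_i(\mathrm{Frob}_v)\sum_{j\in\Zn}j\,\ord_{\gamma^{-j}w}(\beta_i).
\]
We substitute $(\beta_i)=s(Du_i)+\fB_i-\gamma\fB_i$. The first term contributes $j_0\,\ord_v(u_i)$ to the inner sum, with $j_0$ independent of $i$. These contributions cancel, by~(\ref{eq:theta}). If $o_j=\ord_{\gamma^{-j}w}(\fB_i)$, the other two terms contribute $\sum_jj(o_j-o_{j+1})=\sum_jo_j$. Hence
\[
\inv_vz=\sum_i\chi_i(\mathrm{Frob}_v)\,\ord_v(N\fB_i).
\]
The sum of these invariants over all such $v$ is $\langle\theta,\varphi\rangle$.

(d) The places above $\ell$ are the $d$ places $v=\tilde\sigma\fL\cap F$. Their classes are trivial in $\bar A$, so the $\chi_i$ vanish on the decomposition group of $\tilde\sigma\fL$. On this group, therefore, $z=-\psi\cup e_\theta$ and $e_\theta$ is an unramified homomorphism. Transporting to $\fL$ by $\tilde\sigma^{-1}$, which leaves $\psi$ unchanged, and using~(\ref{eq:psi}), we obtain
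\[
\inv_vz=-\log_\zeta\left(\tilde\sigma^{-1}e_\theta(\tilde\sigma g\tilde\sigma^{-1})\right).
\]
The sum of these invariants is $-\Phi_\theta(g)$.

Since all the invariants of $z$ add up to zero, (\ref{eq:claim}) follows. By \v{C}ebotarev's theorem, suitable primes $\fL$ exist for each $g\in\cG$. So~(\ref{eq:claim}) and~(\ref{eq:invariant}) show that there is a unique $\Phi(g)\in\cE^\Delta$ with $\langle\theta,\Phi(g)\rangle=\Phi_\theta(g)$ for all $\theta$. The map $\Phi$ is a homomorphism because each $\Phi_\theta$ is, and (i) is proved.

Finally, let $x$ and $y$ be as in (ii). The $k_i$ vanish on $x$ and on $[\Gamma,\Gamma]$, so~(\ref{eq:cochain}) gives
\[
e_\theta(xyx^{-1}y^{-1})=e_\theta(xy)-e_\theta(yx)=\sum_i\chi_i(x)k_i(y).
\]
The same formula holds for the conjugates of $x$ and $y$ by $\tilde\sigma$. We have $a(\tilde\sigma x\tilde\sigma^{-1})=\sigma a(x)$ and $\log_\zeta(\tilde\sigma^{-1}k_i(\tilde\sigma y\tilde\sigma^{-1}))=\xi_y(\sigma^{-1}u_i)$. Hence
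\[
\Phi_\theta(xyx^{-1}y^{-1})=\sum_i\chi_i\left(\sum_{\sigma\in\Delta}\xi_y(\sigma^{-1}u_i)\,\sigma a(x)\right),
\]
which is (ii).\ePf

We can now prescribe, up to fixed multiples, all the data attached to $\fL$.

\begin{prop}\label{prop:primes}
Let $f\in\Hom_\Delta(W,A)$ and take $c:=f(0,1)$. For a set of prime numbers $\ell$ of positive lower density, there is an admissible prime $\fL$ above $\ell$ such that
\begin{itemize}
\item[(i)] $\lambda_\fL\equiv 32d^2\lambda\pmod n$ on $E$,
\item[(ii)] the class of $\fL\cap F$ is $16d^3c$, and
\item[(iii)] $[\varphi_\fL]$ is the class of $16d^3f|_{W'}$ in $\cE$.
\end{itemize}
\end{prop}
\bPf In Theorem~\ref{thm:rec}(ii) we may take $a(x)$ to be any element of $2dA$, by Lemma~\ref{lem:elements}(iii). We may take $\xi_y|_{W'}$ to be any element of $4\,\Hom(W',\Zn)$, by Lemma~\ref{lem:elements}(i) and Remark~\ref{rem:extend}. Since $W'$ is free, maps of rank one generate $\Hom(W',\bar A)$. Hence
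\begin{equation}\label{eq:comm}
\Phi([\Gamma,\Gamma])\supset 8d\,\Tr(\cE).
\end{equation}
By Lemma~\ref{lem:elements}(ii) and (iii), there is $g_0\in\Gamma$ with $\xi_{g_0}\equiv4\xi\pmod n$ and $a(g_0)=2dc$. It lies in $\cG$, because $\xi$ kills $\Q^\times$ and $W'$. Both $\Phi(g_0)$ and the class of $f|_{W'}$ are fixed by $\Delta$, so $8d^2\Phi(g_0)$ and the class of $16d^3f|_{W'}$ lie in $8d\,\Tr(\cE)$. By~(\ref{eq:comm}) we can choose $g_1\in[\Gamma,\Gamma]$ such that $g:=g_0^{8d^2}g_1$ is sent by $\Phi$ to the class of $16d^3f|_{W'}$. We also have $\xi_g\equiv32d^2\xi\pmod n$ and $a(g)=16d^3c$. The result follows from Theorem~\ref{thm:rec}(i) and \v{C}ebotarev's theorem.\ePf

\section{Pencils over $\Z_p$}\label{sec:pencil}

Let $Y$ be a $\Z_p$-lattice and $v:Y\to\bar\Q_p$ a linear map. We put
\[
\|v\|_Y:=\max_{y\in Y}|v(y)|.
\]
Linear maps are extended to $Y\otimes\bar\Q_p$ without comment. The next proposition says that $D$ can be completed to a pencil which is nowhere close to being degenerate. The pencil we use is a weighted version of Kronecker's singular block.

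\begin{prop}\label{prop:pencil}
For each prime number $p$ there is $Z\in\Hom_{\Z_p\Delta}(W_p,P_p)$ such that
\[
\|v\circ(D+tZ)\|_{W_p}\geq|d^3t|\,\|v\|_{P_p}
\]
for all $t\in\bar\Q_p$ and all linear maps $v:P_p\to\bar\Q_p$.
\end{prop}
\bPf Put $W^+=\fM W_p$ and $P^+=\fM P_p$. We shall construct an $\fM$-homomorphism $Z^+:W^+\to P^+$ such that
\begin{equation}\label{eq:plus}
\|v\circ(D+tZ^+)\|_{W^+}\geq|dt|\,\|v\|_{P^+}
\end{equation}
for all $t$ and $v$. This suffices. Indeed, by (M1), $Z:=dZ^+$ maps $W_p$ into $P_p$, and we have $\|\cdot\|_{W_p}\geq|d|\,\|\cdot\|_{W^+}$ and $\|\cdot\|_{P^+}\geq\|\cdot\|_{P_p}$.

We may treat each factor $M_r(\cO)$ of $\fM$ separately. Put $V=\cO^r$ and extend $|\cdot|$ to the division algebra. The map $D$ is rationally surjective, and its kernel contains $\Z\Delta$. So by (M3) the relevant components can be written
\[
P^+=\bigoplus_{j=1}^qP_j,\qquad W^+=W''\oplus\bigoplus_{j=0}^qW_j,\qquad\mbox{with $P_j=W_j=V$},
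\]
where $D$ kills $W''\oplus W_0$ and, for $j\geq1$, maps $W_j$ to $P_j$ by right multiplication by a non-zero $\delta_j\in\cO$. We number the summands so that $|\delta_1|\leq\cdots\leq|\delta_q|$. Let $Z^+$ be the identity map $W_j\to P_{j+1}$ for $0\leq j<q$, and zero on $W_q$ and $W''$.

For $x=(x_i)\in V\otimes\Q_p$ put $\|x\|=\max_i|x_i|$, and for a linear map $v:V\to\bar\Q_p$ put $\|v\|^*=\sup_{x\neq0}|v(x)|/\|x\|$. Then $\|v\circ\delta_j\|^*=|\delta_j|\,\|v\|^*$. Furthermore
\begin{equation}\label{eq:norms}
|d|\,\|v\|^*\leq\|v\|_V\leq\|v\|^*.
\end{equation}
If $p\mid d$, this holds because every $x\neq0$ can be scaled by a power of $p$ so that $|p|<\|x\|\leq1$. If $p\nmid d$, the two norms agree by (M2).

Let $t\neq0$ and $v\neq0$. Write $v_j$ for the restriction of $v$ to $P_j$, and put $\rho=\max_j\|v_j\|^*$. With the conventions $v_0\circ\delta_0=0$ and $v_{q+1}=0$, the restriction of $v\circ(D+tZ^+)$ to $W_j$ is $v_j\circ\delta_j+tv_{j+1}$. In view of~(\ref{eq:norms}), it is enough to derive a contradiction from the assumption that
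\begin{equation}\label{eq:small}
\|v_j\circ\delta_j+tv_{j+1}\|^*<|t|\rho\qquad\mbox{for $0\leq j\leq q$.}
\end{equation}
Let $i$ be the number of indices $j\geq1$ with $|\delta_j|\leq|t|$. Applying~(\ref{eq:small}) for $j=0,1,\ldots,i$ in turn, we find that $\|v_1\|^*,\ldots,\|v_{i+1}\|^*$ are all less than $\rho$. For $j>i$, (\ref{eq:small}) gives $|\delta_j|\,\|v_j\|^*\leq|t|\rho$. Since $|\delta_j|>|t|$, we again have $\|v_j\|^*<\rho$. This contradicts the definition of $\rho$.\ePf

Such a pencil cannot have a large square factor, even approximately:

\begin{prop}\label{prop:factor}
Let $Z$ be as in Proposition~\ref{prop:pencil}. Let $P'$ be a $\Z_p$-sublattice of finite index in $P_p$ containing $D(W_p)$, and let $H:P'\to P_p$ be a $\Z_p$-linear map. Suppose that
\[
J:=16d^3Z+H\circ D
\]
maps $W_p$ into $m^{-9}P'$. Then $m^{21}P_p\subset P'$.
\end{prop}
\bPf For $t\in\bar\Q_p$ we have the identity
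\[
(1-tH)(D+tJ)=D+16d^3tZ-t^2HJ.
\]
Suppose that $0<|t|<|m|^{15}$, and let $v:P_p\to\bar\Q_p$ be linear and non-zero. Since $16d^6$ divides $m^6$, Proposition~\ref{prop:pencil} gives
\[
\|v\circ(D+16d^3tZ)\|_{W_p}\geq|m^6t|\,\|v\|_{P_p}.
\]
On the other hand,
\[
\|t^2v\circ HJ\|_{W_p}\leq|t^2m^{-9}|\,\|v\|_{P_p}<|m^6t|\,\|v\|_{P_p}.
\]
The matrix of $D+tJ$ with respect to bases of $W_p$ and $P'$ has entries of absolute value at most $1$. Consequently
\begin{equation}\label{eq:lower}
\|v\circ(1-tH)\|_{P'}\geq\|v\circ(1-tH)(D+tJ)\|_{W_p}\geq|m^6t|\,\|v\|_{P_p}.
\end{equation}
Let $Q(t)$ be the square matrix of $1-tH$ with respect to bases of $P'$ and $P_p$. By~(\ref{eq:lower}), $Q(t)$ is invertible for $0<|t|<|m|^{15}$, and the entries of its inverse have absolute value at most $|m^6t|^{-1}$. The matrix $Q(0)$ represents the inclusion of $P'$ in $P_p$, so it too is invertible.

Each entry of $Q(t)^{-1}$ is therefore a rational function without poles in the disc $|t|<|m|^{15}$ of $\bar\Q_p$, and so is given there by a convergent power series. By the maximum principle, its value at $0$ is bounded by its supremum on any circle $|t|=\rho$, where $\rho\in|\bar\Q_p^\times|$ and $\rho<|m|^{15}$. Letting $\rho$ tend to $|m|^{15}$, we see that the entries of $Q(0)^{-1}$ have absolute value at most $|m|^{-21}$.\ePf

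\section{The Case $K=F$}\label{sec:galois}

\noindent\textsc{Proof of Theorem~\ref{thm:galois}}\ There is nothing to prove if $h=1$. Otherwise we set
\[
r_p:=\ord_p(hm^{5d})\quad\mbox{for $p\mid h$},\qquad n_0:=\prod_{p\mid h}p^{r_p(r_p+1)},
\]
and let $n$ be a multiple of $n_0$, so that Hypothesis~\ref{hyp} holds. For each $p\mid h$ choose $Z$ as in Proposition~\ref{prop:pencil} and compose it with $P_p\to A_p$. These composites are the components of a map $f\in\Hom_\Delta(W,A)$. Let $c$, $\ell$ and $\fL$ be given by Proposition~\ref{prop:primes}, and use the notation of Subsection~\ref{sec:phi}. We fix $p\mid h$ and show that $m^{21}A_p$ capitulates in $L$.

Put $X=\Cl(L)_p$. By Lemma~\ref{lem:lambda} and Proposition~\ref{prop:primes}(i), the $p$-part of $(I/nI)/\lambda_\fL(E)$ is a quotient of $I_p/m^5I_p$. So Lemma~\ref{lem:genus} gives
\begin{equation}\label{eq:genus}
m^5\ker(N:X\to A_p)\subset TX,\qquad |X/TX|\leq p^{r_p}.
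\end{equation}
Write $X[T^k]$ for the kernel of $T^k$ on $X$, and $B_k$ for its image in $X/TX$. The $B_k$ form an increasing sequence, so we can fix $k$ such that
\[
1\leq k\leq r_p+1,\qquad B_k=B_{k+1}.
\]
Since $N$ kills $TX$, the subgroup $C:=N(X[T^k])$ of $A_p$ is also equal to $N(X[T^{k+1}])$.

We show first that $C$ capitulates. We have
\[
|X[T^k]|\leq|X[T]|^k=|X/TX|^k\leq p^{r_p(r_p+1)}.
\]
The ideal $(p,T)$ of $\Z_p[\gamma]$ acts nilpotently on $X[T^k]$, so its $r_p(r_p+1)$-th power acts as zero. The element $\nu:=1+\gamma+\cdots+\gamma^{n-1}$ is divisible by the product of the elements $\sum_{j=0}^{p-1}\gamma^{jp^i}$ for $0\leq i<\ord_p(n)$, each of which lies in $(p,T)$. Hence $\nu$ kills $X[T^k]$. But $\nu$ is the composite of $N$ with the extension map $A_p\to X$, so $C$ capitulates in $L$.

It remains to prove that $m^{21}A_p\subset C$. The map $s$ induces a linear map $s:P_p\to X$, and $Ns$ is the natural surjection $P_p\to A_p$. Define
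\[
P':=\{x\in P_p\,:\,s(x)\in X[T^k]+TX\}.
\]
This is a sublattice of finite index whose image in $A_p$ lies in $C$. Conversely, (\ref{eq:genus}) shows that
\begin{equation}\label{eq:converse}
\mbox{if the class of $x\in P_p$ lies in $C$, then $m^5x\in P'$.}
\end{equation}
Using bases, and equation~(\ref{eq:beta}), we can choose $\Z_p$-linear maps $\eta:P'\to X$ and $y:W'_p\to X$ such that
\[
s(x)+T\eta(x)\in X[T^k],\qquad s(Du)=Ty(u),
\]
and such that $Ny(u)$ has image $\varphi(u)$ in $\bar A_p$. In particular $D(W_p)\subset P'$. Taking $x=Du$, we see that $T(y(u)+\eta(Du))$ lies in $X[T^k]$. Thus $y(u)+\eta(Du)$ lies in $X[T^{k+1}]$, and by the choice of $k$,
\begin{equation}\label{eq:stable}
Ny(u)+N\eta(Du)\in C\qquad\mbox{for all $u\in W'_p$.}
\end{equation}

Let $c_p$ be the component of $c$ in $A_p$. Each prime of $F$ above $\ell$ is the norm of a prime of $L$ fixed by $\gamma$. So Proposition~\ref{prop:primes}(ii) gives
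\begin{equation}\label{eq:c}
16d^3\,\Z_p\Delta c_p\subset C.
\end{equation}
By Proposition~\ref{prop:primes}(iii), there is a linear map $H_0:P_p\to A_p$ such that
\begin{equation}\label{eq:phi}
Ny(u)\equiv16d^3f(u)+H_0(Du)\pmod{\Z_p\Delta c_p}\qquad\mbox{for all $u\in W'_p$.}
\end{equation}
Let $H:P'\to P_p$ be a linear lift of $H_0+N\eta$, and put $J=16d^3Z+H\circ D$. If $u\in W'_p$, then the class of $J(u)$ lies in $C+\Z_p\Delta c_p$, by~(\ref{eq:stable}) and~(\ref{eq:phi}). If $u$ lies in the summand $\Z_p\Delta$ of $W_p$, then $Du=0$ and the class of $J(u)$ lies in $\Z_p\Delta c_p$. Since $16d^3$ divides $m^4$, it follows from~(\ref{eq:c}) that the class of $m^4J(u)$ lies in $C$ for every $u\in W_p$. By~(\ref{eq:converse}),
\[
J(W_p)\subset m^{-9}P'.
\]
Proposition~\ref{prop:factor} now gives $m^{21}P_p\subset P'$, and hence $m^{21}A_p\subset C$. As this holds for every $p\mid h$ with the same $\ell$, the theorem is proved.\ePf

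\rem We have made no attempt to minimise the power of $m$. The factors of $d$ come mainly from (M1) and from~(\ref{eq:comm}), which lets us alter $[\varphi_\fL]$ only by traces. The factors of $2$ come mainly from separating the Hilbert class field from the Kummer extensions in Lemma~\ref{lem:elements}. We expect that a proof of $C(K,p)$ for all $K$ and all $p\mid d$ would need information about the relations in $\Cl(L)$ modulo higher powers of $T$, which Theorem~\ref{thm:rec} does not provide.

\begin{thebibliography}{99}
\bibitem{Bosca} S.~Bosca, \emph{Principalization of ideals in abelian extensions of number fields}, Int.\ J.\ Number Theory \textbf{5} (2009), 527--539.
\bibitem{Gras97} G.~Gras, \emph{Principalisation d'id\'eaux par extensions absolument ab\'eliennes}, J.\ Number Theory \textbf{62} (1997), 403--421.
\bibitem{GrasCH} G.~Gras, \emph{The Chevalley--Herbrand formula and the real abelian Main Conjecture}, arXiv preprint, 2022.
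\bibitem{GrasNorm} G.~Gras, \emph{Algebraic norm and capitulation of $p$-class groups in ramified cyclic $p$-extensions}, arXiv preprint, 2022.
\bibitem{Greenberg} R.~Greenberg, \emph{On the Iwasawa invariants of totally real number fields}, Amer.\ J.\ Math.\ \textbf{98} (1976), 263--284.
\bibitem{Kurihara} M.~Kurihara, \emph{On the ideal class groups of the maximal real subfields of number fields with all roots of unity}, J.\ Eur.\ Math.\ Soc.\ \textbf{1} (1999), 35--49.
\bibitem{LLSWW} Y.~H.~J.~Lam, Y.~Liu, R.~Sharifi, P.~Wake and J.~Wang, \emph{Generalized Bockstein maps and Massey products}, arXiv:2004.11510.
\bibitem{MS} A.~Morgan and A.~Smith, \emph{The Cassels--Tate pairing for finite Galois modules}, arXiv:2103.08530.
\bibitem{Redei} L.~R\'edei, \emph{Ein neues zahlentheoretisches Symbol mit Anwendungen auf die Theorie der quadratischen Zahlk\"orper.~I}, J.\ Reine Angew.\ Math.\ \textbf{180} (1939), 1--43.
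\bibitem{Reiner} I.~Reiner, \emph{Maximal Orders}, Academic Press, London, 1975.
\bibitem{Sharifi} R.~Sharifi, \emph{Massey products and ideal class groups}, J.\ Reine Angew.\ Math.\ \textbf{603} (2007), 1--33.
\bibitem{Smith} A.~Smith, \emph{Governing fields and statistics for $4$-Selmer groups and $8$-class groups}, arXiv preprint, 2016.
\bibitem{Yamamoto} Y.~Yamamoto, \emph{On unramified Galois extensions of quadratic number fields}, Osaka J.\ Math.\ \textbf{7} (1970), 57--76.
\end{thebibliography}
\end{document}
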